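\documentclass{article}
\usepackage{latexsym}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{Equivalent curves detect constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\section{Introduction}

On a closed hyperbolic surface, some distinct closed geodesics have equal length for a purely algebraic reason (\cite{H}, \cite{Ran}).
A simple instance comes from the relation
\begin{equation} \label{trace}
tr(A^{2}BAB^{-1}) = tr(A^{2}B^{-1}AB), \qquad A,B \in SL_{2}({\mathbb C}).
\end{equation}
Relations of this kind also produce coincidences in hyperbolic $3$-manifolds (see \cite{Mas}).
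A generic Riemannian metric has no such coincidences \cite{Abr}, so one may ask how much of the geometry they remember.

Let $g$ be a metric on a closed manifold $M$, and let $\ell_{g}(\gamma)$ be the least length of a loop freely homotopic to $\gamma \in \pi_{1}(M)$.
Following Hao \cite{Hao}, the {\em marked length pattern} of $g$ is the relation
$${\cal R}(g) = \{ (\gamma,\gamma') \, | \, \ell_{g}(\gamma) = \ell_{g}(\gamma') \}.$$
It records which lengths are equal, but not their values.

\begin{problem} \label{pattern}
Let $g_{0}$ be a hyperbolic metric on $M$, and let $g$ be a negatively curved Riemannian metric with ${\cal R}(g_{0}) \subset {\cal R}(g)$.
Must $g$ have constant curvature?
\end{problem}

Under the much stronger hypothesis $\ell_{g} = \ell_{g_{0}}$, the answer is ``yes'' by marked length spectrum rigidity (\cite{O}, \cite{Cr}, \cite{Ham}).
The closest earlier result is due to Hao \cite{Hao}, who showed that $g$ is homothetic to $g_{0}$ whenever $g_{0}$ is {\em arithmetic}.
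An arithmetic lattice has a dense commensurator, which supplies a large stock of coincidences.
A non-arithmetic lattice does not, and as far as we know that case has remained open.
Other ways of discarding information have also been studied.
McShane and Parlier \cite{MP} distinguish hyperbolic metrics from one another by the order of the lengths, and Humbert \cite{Hum} recognizes them among suitably pinched surfaces by the unmarked values.

The coincidences coming from (\ref{trace}) are not confined to hyperbolic metrics.
They persist in every sum of hyperbolic length functions.
Moreover, Leininger \cite{L} proved that curves with equal length in all hyperbolic structures on a surface also have equal length in the singular flat metric of every holomorphic quadratic differential.
So a solution of Problem \ref{pattern} based on (\ref{trace}) has to use the smoothness of $g$, and there is a second question.

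\begin{problem} \label{flatproblem}
Which other singular flat metrics share these coincidences?
\end{problem}

We solve Problem \ref{pattern} for all closed manifolds of dimension $2$ and $3$, and Problem \ref{flatproblem} for metrics with finite holonomy.
In both cases the single relation (\ref{trace}) is enough.
We use the following terminology.

\begin{definition} \
\begin{itemize}
\item A function $\ell : \pi_{1}(M) \rightarrow {\mathbb R}$ satisfies the {\em Horowitz identity} if
$$\ell(a^{2}bab^{-1}) = \ell(a^{2}b^{-1}ab) \quad \mbox{ for all } a,b \in \pi_{1}(M).$$
\item A {\em flat metric} on a closed orientable surface of genus at least $2$ is a Euclidean cone metric with all cone angles greater than $2\pi$ and with finite rotational holonomy group.
It is {\em branched flat} if this group lies in $\{ \pm 1 \}$.
\end{itemize}
\end{definition}

Thus flat metrics are those defined by holomorphic $q$-differentials, for any $q$ (see \cite{Ban} for curves of equal length in these metrics).
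Branched flat metrics are those defined by quadratic differentials.

\begin{theorem} \label{main}
Let $g$ be a smooth negatively curved metric on a closed orientable manifold of dimension $2$ or $3$. Then
$$\ell_{g} \mbox{ satisfies the Horowitz identity } \Leftrightarrow \ g \mbox{ has constant curvature.}$$

Furthermore, the length function of a flat metric satisfies the Horowitz identity if and only if the metric is branched flat.
\end{theorem}

\begin{corollary} \label{maincor}
Let $(M,g_{0})$ be any closed hyperbolic manifold of dimension $2$ or $3$, and let $g$ be a smooth negatively curved metric with ${\cal R}(g_{0}) \subset {\cal R}(g)$.
Then $g$ has constant curvature.
In dimension $3$, $g$ is isometric to a constant multiple of $g_{0}$ by a map homotopic to the identity.
\end{corollary}

Our first step resembles an argument in \cite{L}: an equality of lengths that holds along a degenerating sequence leaves behind an equality at infinity, where it can be read in terms of geodesic currents.
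In \cite{L} the curves are fixed and the metric degenerates.
Here the metric is fixed, and we send $b$ to infinity.

Section 2 collects the facts we need about cross ratios and currents.
In Section 3 we pass to the limit in the Horowitz identity, and find that each $a \in \pi_{1}(M)$ moves all points at infinity by the same amount, as measured by a cross ratio.
In Section 4 we use this to build an invariant projective structure on the circle at infinity of a surface.
In Section 5 we show that, in dimension $3$, it forces the two unstable eigenvalues of every closed geodesic to have the same modulus.
Section 6 treats flat metrics and completes the proofs.
Section 7 contains some consequences and questions.

\section{Background} \label{background}

Unless stated otherwise, $M$ is closed and orientable, $\Gamma = \pi_{1}(M)$, and Riemannian metrics are $C^{\infty}$.

\subsection{The boundary and cross ratios} \label{crossprelim}

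Fix a negatively curved metric on $M$.
Let $H$ be the universal cover and $\overline{H} = H \cup \partial H$ its compactification.
Each $a \neq 1$ in $\Gamma$ has an axis, running from its repelling fixed point $a^{-}$ to its attracting fixed point $a^{+}$.
We write
$$\Omega_{a} = \partial H \setminus \{ a^{-},a^{+} \}.$$
We will use the following standard facts.
Elements with different axes have no common fixed point.
The pairs $(a^{-},a^{+})$ are dense in $\partial H \times \partial H$, and $\Gamma$ has a dense orbit in this space.
Finally, if $o \in H$, $\gamma_{k}o \rightarrow \xi \in \partial H$ and $\gamma_{k}^{-1}o \rightarrow \eta$, then $\gamma_{k} \rightarrow \xi$ uniformly on compact subsets of $\overline{H} \setminus \{ \eta \}$.
We call this the {\em convergence property}.

The {\em cross ratio} of a pseudo-metric $d$ on $H$ is
$$[p,p';q,q'] = d(p,q) + d(p',q') - d(p,q') - d(p',q).$$
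It vanishes if $p = p'$ or $q = q'$, and it satisfies
\begin{equation} \label{cocycle}
[p,p';q,q'] + [p,p';q',q''] = [p,p';q,q''].
\end{equation}

\begin{definition}
A pseudo-metric $d$ on $H$ is {\em admissible} if it is continuous, $\Gamma$-invariant and additive along the geodesics of $H$, and if its cross ratio extends continuously to those quadruples in $\overline{H}$ for which $\{ p,p' \} \cap \{ q,q' \}$ contains no point of $\partial H$.
In this case we set $\ell_{d}(a) = d(p,ap)$ for $p$ on the axis of $a$, and $\ell_{d}(1) = 0$.
\end{definition}

The Riemannian distance is admissible (see \cite{O2} or \cite{Bou}), and its length function is the usual one.

\subsection{Geodesic currents} \label{currentprelim}

Let $M = S$ be a surface, and take the fixed metric to be hyperbolic.
A {\em geodesic current} $\mu$ is a $\Gamma$-invariant Radon measure on the space of unoriented geodesics of $H$.
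We write $I(\mu,a)$ for its intersection number with the closed curve determined by $a$ (see \cite{Bon}).
For disjoint arcs $J,J' \subset \partial H$, we write $J \times J'$ for the set of geodesics joining $J$ to $J'$.

Suppose that $\mu$ has no atoms.
Then the geodesics through any given point of $\overline{H}$ form a null set (see \cite{Mar}, \cite{DM}).
Let $d_{\mu}(p,q)$ be the measure of the set of geodesics separating $p$ from $q$.
This is a continuous invariant pseudo-metric, additive along geodesics, with length function $I(\mu,\cdot)$.
Checking the contribution of each geodesic gives
\begin{equation} \label{currentcross}
[p,p';q,q'] = 2\mu( p,q' \, | \, p',q ) - 2\mu( p,q \, | \, p',q' ),
\end{equation}
where $\mu(p,q \, | \, p',q')$ is the measure of the set of geodesics separating $\{ p,q \}$ from $\{ p',q' \}$.
Suppose the four points converge to a quadruple of the kind allowed above.
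Then the segments from $\{ p,p' \}$ to $\{ q,q' \}$ all meet a fixed ball, and hence so does every geodesic counted in (\ref{currentcross}).
By dominated convergence, $d_{\mu}$ is admissible and (\ref{currentcross}) holds in the limit.

A negatively curved or flat metric $g$ on $S$ has a {\em Liouville current} $\mu_{g}$, with
$$I(\mu_{g},a) = \ell_{g}(a)$$
(see \cite{O} and \cite{BL}, respectively).
It is the image, under the endpoint map, of the suitably normalized Liouville measure on the complete $g$-geodesics of the universal cover.
In the flat case one uses only the geodesics that miss the cone points.
In both cases $\mu_{g}$ has no atoms.

If $g$ is negatively curved, then the weak stable and unstable foliations of its geodesic flow are $C^{1}$ \cite{HP}.
In the universal cover, the leaf space of each is the circle $\partial H$, and the flip $v \mapsto -v$ exchanges the two foliations.
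So $\partial H$ has a $\Gamma$-invariant $C^{1}$ structure for which the endpoint map is a $C^{1}$ diffeomorphism from the space of oriented $g$-geodesics to the space of pairs of distinct points.
The Liouville measure is given by a smooth area form, so we have the following.

\begin{proposition} \label{density}
If $g$ is a negatively curved metric on $S$, then $\partial H$ has a $\Gamma$-invariant $C^{1}$ structure in which $\mu_{g}$ has a continuous positive density.
\end{proposition}
\rightline{$\Box$}

\subsection{Two rigidity theorems}

We will finish the proofs in dimensions $2$ and $3$ with the following results, from \cite{O}, \cite{Cr} and \cite{But}.

\begin{theorem} \label{otal}
(Otal, Croke) Two negatively curved metrics on a closed surface with the same length function on $\Gamma$ are isometric.
\end{theorem}

\begin{theorem} \label{butler}
(Butler) Let $M$ be a closed negatively curved manifold of dimension at least $3$.
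Suppose that, for each periodic orbit of the geodesic flow, all eigenvalues of the derivative of the return map on the unstable space have the same modulus.
Then $M$ has constant curvature.
\end{theorem}

\section{The Horowitz identity at infinity} \label{infinity}

We first record the classical implication in Theorem \ref{main}.
For a representation $\rho : \Gamma \rightarrow PSL_{2}({\mathbb C})$, let $\ell_{\rho}(\gamma)$ be the translation length of $\rho(\gamma)$ in ${\mathbb H}^{3}$.

\begin{proposition} \label{easy}
Every $\ell_{\rho}$ satisfies the Horowitz identity.
In particular, so does $\ell_{g}$ when $g$ has constant negative curvature and $M$ has dimension $2$ or $3$.
\end{proposition}

\noindent
{\bf Proof.}
Let $A,B \in SL_{2}({\mathbb C})$ be lifts of $\rho(a),\rho(b)$, and put $A' = BAB^{-1}$.
The two sides of (\ref{trace}) are $tr(A^{2}A')$ and $tr(A'^{2}A)$.
By the Cayley--Hamilton theorem, both equal $tr(A)tr(AA') - tr(A)$.
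The trace determines the translation length.\\
\rightline{$\Box$}

For the rest of this section, $d$ is an admissible pseudo-metric and $\ell = \ell_{d}$.
For $a \neq 1$ and $\xi \in \Omega_{a}$, define
$$\Delta_{a}(\xi) = [\xi,a^{-};a\xi,a^{+}].$$
For example, if $a$ acts on $\partial {\mathbb H}^{3}$ by $z \mapsto \kappa z$ with $|\kappa| > 1$, then $\Delta_{a} = 2 \log |1 - \kappa^{-1}|$.
The next proposition is the only consequence of the Horowitz identity that we will use.

\begin{proposition} \label{constant}
If $\ell$ satisfies the Horowitz identity, then $\Delta_{a}$ is constant on $\Omega_{a}$ for every $a \neq 1$.
\end{proposition}

The proof requires two lemmas.

\begin{lemma} \label{split}
Let $a$ and $c$ be nontrivial elements with different axes, and let $o$ lie on the axis of $c$.
Put $p_{k} = c^{k}o$ and $q_{k} = c^{-k}o$.
For fixed $i,j \geq 1$,
$$\ell(a^{j}c^{2k}a^{i}c^{-2k}) - d(p_{k},a^{j}p_{k}) - d(q_{k},a^{i}q_{k}) \rightarrow 0 \quad \mbox{ as } k \rightarrow \infty.$$
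\end{lemma}

\noindent
{\bf Proof.}
Let $\alpha = c^{-k}a^{j}c^{k}$ and $\beta = c^{k}a^{i}c^{-k}$.
The expression in the statement equals
$$\ell(\alpha\beta) - d(o,\alpha o) - d(o,\beta o).$$
We have $\alpha^{\pm 1}o = c^{-k}(a^{\pm j}p_{k})$ and $a^{\pm j}p_{k} \rightarrow a^{\pm j}c^{+} \neq c^{+}$.
Hence $\alpha^{\pm 1}o \rightarrow c^{-}$.
In the same way, $\beta^{\pm 1}o \rightarrow c^{+}$.

Let $U^{\pm}$ be disjoint closed neighborhoods of $c^{\pm}$ in $\overline{H}$.
For large $k$, the convergence property gives $\alpha^{\pm 1}(U^{+}) \subset U^{-}$ and $\beta^{\pm 1}(U^{-}) \subset U^{+}$.
So $\alpha\beta$ has its attracting fixed point in $U^{-}$ and its repelling fixed point in $U^{+}$, and the reverse holds for $\beta\alpha$.
Thus the axes of $\alpha\beta$ and $\beta\alpha$ converge to the axis of $c$, directed toward $c^{-}$ and $c^{+}$ respectively.

Since $\alpha$ carries the axis of $\beta\alpha$ to that of $\alpha\beta$, the Riemannian distances from $o$, $\alpha o$ and $\alpha\beta o$ to the axis of $\alpha\beta$ all tend to $0$.
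Their projections to this axis occur in that order, because $\alpha o \rightarrow c^{-}$ and $\beta o \rightarrow c^{+}$.
By cocompactness, $d(x,x')$ tends to $0$ uniformly with the Riemannian distance from $x$ to $x'$.
The lemma now follows from additivity along the axis.\\
\rightline{$\Box$}

\begin{lemma} \label{limit}
If $p \in H$ tends to $\xi \in \Omega_{a}$, then
$$d(p,a^{2}p) - d(p,ap) \rightarrow \ell(a) + \Delta_{a^{2}}(\xi) - \Delta_{a}(\xi).$$
\end{lemma}

\noindent
{\bf Proof.}
Fix $o$ on the axis of $a$, and let $r$ tend to $a^{-}$ along this axis.
For any $x \in H$, once $r$ has passed $o$ we have
$$d(r,ax) - d(r,x) = d(a^{-1}r,x) - d(r,x) = [a^{-1}r,r;x,o] + \ell(a).$$
This tends to $[a^{-},a^{-};x,o] + \ell(a) = \ell(a)$.
Taking $x = ap$, we obtain
$$[p,a^{-};a^{2}p,ap] = d(p,a^{2}p) - d(p,ap) - \ell(a).$$
As $p \rightarrow \xi$, the left side tends to $[\xi,a^{-};a^{2}\xi,a\xi]$.
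By (\ref{cocycle}) this equals $\Delta_{a^{2}}(\xi) - \Delta_{a}(\xi)$.\\
\rightline{$\Box$}

\noindent
{\bf Proof of Proposition \ref{constant}.}
Let $c$ be as in Lemma \ref{split}, and take $b = c^{2k}$.
Since $a^{2}b^{-1}ab$ is conjugate to $aba^{2}b^{-1}$, the Horowitz identity and Lemma \ref{split} give
$$\big( d(p_{k},a^{2}p_{k}) - d(p_{k},ap_{k}) \big) - \big( d(q_{k},a^{2}q_{k}) - d(q_{k},aq_{k}) \big) \rightarrow 0.$$
By Lemma \ref{limit}, $\Delta_{a^{2}} - \Delta_{a}$ takes the same value at $c^{+}$ and at $c^{-}$.
These pairs are dense in $\Omega_{a} \times \Omega_{a}$, so $\Delta_{a^{2}} - \Delta_{a}$ is constant.

The same holds for every power of $a$, and so $\Delta_{a} - \Delta_{a^{n}}$ is constant whenever $n$ is a power of $2$.
For each $\xi$ we have $\Delta_{a^{n}}(\xi) \rightarrow [\xi,a^{-};a^{+},a^{+}] = 0$.
Therefore $\Delta_{a}$ is a pointwise limit of constant functions.\\
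\rightline{$\Box$}

In the next two sections we apply this to high powers of $a$, in the form
\begin{equation} \label{balanced}
\Delta_{a^{2n}}(\xi) = [a^{-n}\xi,a^{-};a^{n}\xi,a^{+}].
\end{equation}
These numbers are exponentially small, and we will compute their leading term.
Extracting dynamical data from exponentially small corrections to lengths is a technique used for billiards in \cite{BDKL}.

\section{Surfaces} \label{surfaces}

\begin{proposition} \label{dim2}
If $g$ is a negatively curved metric on a surface $S$ and $\ell_{g}$ satisfies the Horowitz identity, then $g$ has constant curvature.
\end{proposition}

We use the pseudo-metric $d_{\mu}$, where $\mu = \mu_{g}$.
The points $a^{-},\xi,a\xi,a^{+}$ occur in this order along an arc of the circle, so (\ref{currentcross}) becomes
\begin{equation} \label{box}
\Delta_{a}(\xi) = -2\mu \big( (a^{-},\xi) \times (a\xi,a^{+}) \big).
\end{equation}

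Choose an angular coordinate on $\partial H$ for the $C^{1}$ structure of Proposition \ref{density}, and let $f$ be the density of $\mu$.
It is symmetric, and for $\gamma \in \Gamma$ we have
\begin{equation} \label{invariance}
f(\gamma\zeta,\gamma\eta) \, \gamma'(\zeta) \, \gamma'(\eta) = f(\zeta,\eta).
\end{equation}
For distinct $\zeta,\eta \in \partial H$, define a function on $\partial H \setminus \{ \zeta \}$ by
$$h_{\zeta,\eta}(\xi) = \int_{\eta}^{\xi} f(\zeta,t) \, dt,$$
where the signed integral is taken along the arc that avoids $\zeta$.
This function is $C^{1}$ with positive derivative.
Changing $\eta$ changes it by an additive constant, and (\ref{invariance}) gives
\begin{equation} \label{equivariance}
h_{\gamma\zeta,\gamma\eta} \circ \gamma = \frac{h_{\zeta,\eta}}{\gamma'(\zeta)}.
\end{equation}

\begin{lemma} \label{inversion}
For all distinct $\zeta$ and $\eta$, the product $h_{\zeta,\eta} \, h_{\eta,\zeta}$ is a negative constant on $\partial H \setminus \{ \zeta,\eta \}$.
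\end{lemma}

\noindent
{\bf Proof.}
The two integrals run in opposite directions around the circle, so the product is negative.
It depends continuously on $(\zeta,\eta,\xi)$, so it is enough to prove that it is constant when $(\zeta,\eta) = (a^{-},a^{+})$ for some $a \in \Gamma$.

Put $u = h_{a^{-},a^{+}}$, $s = h_{a^{+},a^{-}}$, $\lambda = a'(a^{+})$ and $f_{0} = f(a^{-},a^{+})$.
By (\ref{invariance}), $a'(a^{-}) = 1/\lambda$.
Hence (\ref{equivariance}) gives $u \circ a = \lambda u$ and $s \circ a^{-1} = \lambda s$.

Fix $\xi \in \Omega_{a}$, and consider the shrinking arcs $J_{n} = (a^{-},a^{-n}\xi)$ and $J_{n}' = (a^{n}\xi,a^{+})$.
As $n \rightarrow \infty$, the continuity of $f$ gives
$$\mu(J_{n} \times J_{n}') \sim f_{0}|J_{n}||J_{n}'|, \qquad \lambda^{n}|s(\xi)| \sim f_{0}|J_{n}|, \qquad \lambda^{n}|u(\xi)| \sim f_{0}|J_{n}'|.$$
By (\ref{box}) and the invariance of $\mu$, we have $\Delta_{a^{2n}}(\xi) = -2\mu(J_{n} \times J_{n}')$.
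Therefore
$$\lambda^{-2n}\Delta_{a^{2n}}(\xi) \rightarrow \frac{2s(\xi)u(\xi)}{f_{0}}.$$
By Proposition \ref{constant}, the left side does not depend on $\xi$.\\
\rightline{$\Box$}

\noindent
{\bf Proof of Proposition \ref{dim2}.}
Fix distinct points $\zeta_{0},\eta_{0}$ and let $x = h_{\zeta_{0},\eta_{0}}$.
By Lemma \ref{inversion}, $-1/x$ is a positive multiple of $h_{\eta_{0},\zeta_{0}}$, which is a $C^{1}$ coordinate vanishing at $\zeta_{0}$.
So $x$ extends to a $C^{1}$ diffeomorphism $\partial H \rightarrow {\mathbb R} \cup \{ \infty \}$.

Every $h_{\zeta,\eta}$ is a M\"obius function of $x$.
Indeed, this is clear if $\zeta = \zeta_{0}$.
Otherwise $h_{\zeta,\eta}$ differs by a constant from $h_{\zeta,\zeta_{0}}$, which is a multiple of $1/h_{\zeta_{0},\zeta}$, and $h_{\zeta_{0},\zeta}$ differs by a constant from $x$.
By (\ref{equivariance}),
$$x \circ \gamma^{-1} = \gamma'(\zeta_{0}) \, h_{\gamma\zeta_{0},\gamma\eta_{0}}.$$
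Thus $x$ conjugates the action of $\Gamma$ to an action by elements of $PSL_{2}({\mathbb R})$.
This action is faithful, and it is properly discontinuous and cocompact on triples of distinct points.
So it is the holonomy of a hyperbolic metric $X$ on $S$, and $x$ is the equivariant identification of the circles at infinity.

In the coordinate $x$, the current $\mu_{X}$ is a constant multiple of $dx \, dy/(x-y)^{2}$.
Since $x$ is a $C^{1}$ diffeomorphism, $d\mu_{g}/d\mu_{X}$ is a continuous positive function on pairs of distinct points.
It is $\Gamma$-invariant and $\Gamma$ has a dense orbit, so it is a constant $C$.
Then $\ell_{g} = C\ell_{X}$, and by Theorem \ref{otal} $g$ is isometric to a multiple of $X$.\\
\rightline{$\Box$}

\begin{remark}
The functions $u$ and $s$ linearize $a$ at its two fixed points, and Lemma \ref{inversion} says that the Mather invariant comparing them is trivial.
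The use of a transverse projective structure to recognize constant curvature goes back to Ghys \cite{Gh}, who obtains one from a smoothness hypothesis on the stable foliation.
\end{remark}

\section{Three-manifolds} \label{three}

\begin{proposition} \label{dim3}
If $g$ is a negatively curved metric on a $3$-manifold $M$ and $\ell_{g}$ satisfies the Horowitz identity, then $g$ has constant curvature.
\end{proposition}

Now $H$ carries the metric $g$, and $d$ is the Riemannian distance.
We assume no pinching, so the stable foliation need not be $C^{1}$.
We therefore work near one closed geodesic at a time, with separate charts at its two endpoints.

\subsection{The cross ratio near an axis}

Fix $a \neq 1$ and a point $o$ on its axis.
Let $V \subset T_{o}H$ be the orthogonal complement of the axis.
Using the exponential map, we identify a small ball in $V$ with a disk $N \subset H$.

For $\xi \in \partial H$, let $B_{\xi}(p) = \lim_{z \rightarrow \xi} (d(p,z) - d(o,z))$ be the Busemann function.
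Its first and second derivatives depend continuously on $(\xi,p)$, and its Hessian is positive definite on the orthogonal complement of its gradient (see \cite{HI}).
Since $M$ is closed, each $B_{\xi}$ is smooth, by the stable manifold theorem (see \cite{KH}).
For $\xi \neq \eta$, the function $B_{\xi} + B_{\eta}$ attains its minimum $m(\xi,\eta)$ exactly on the geodesic from $\xi$ to $\eta$, and
\begin{equation} \label{minima}
[\xi,\xi';\eta,\eta'] = m(\xi,\eta) + m(\xi',\eta') - m(\xi,\eta') - m(\xi',\eta).
\end{equation}

For $\eta$ near $a^{+}$, let $x(\eta) \in V$ be the point where the geodesic from $a^{-}$ to $\eta$ crosses $N$.
For $\xi$ near $a^{-}$, let $y(\xi) \in V$ be the point where the geodesic from $\xi$ to $a^{+}$ crosses $N$.
These are homeomorphisms from neighborhoods of $a^{+}$ and $a^{-}$ onto neighborhoods of $0$.
Let $W : V \rightarrow V$ be the Hessian at $0$ of $(B_{a^{-}} + B_{a^{+}})|_{N}$.
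It is symmetric and positive definite.

The next lemma is an infinitesimal form of the relation between cross ratios and symplectic area (compare \cite{O2}, \cite{Ham}).

\begin{lemma} \label{bilinear}
Write $x = x(\eta)$ and $y = y(\xi)$. As $(\xi,\eta) \rightarrow (a^{-},a^{+})$,
$$[\xi,a^{-};\eta,a^{+}] = -\langle Wy,x \rangle + o(|x|^{2} + |y|^{2}).$$
\end{lemma}

\noindent
{\bf Proof.}
Let $v,w \in V$ be the gradients at $0$ of $B_{\xi}|_{N}$ and $B_{\eta}|_{N}$.
Note that $v = 0$ when $\xi = a^{-}$, and $w = 0$ when $\eta = a^{+}$.

The function $(B_{\xi} + B_{\eta})|_{N}$ vanishes at $0$ and has gradient $v + w$ there.
It takes its minimum value $m(\xi,\eta)$ at the point $z$ where the geodesic from $\xi$ to $\eta$ crosses $N$.
Since $z \rightarrow 0$, its Hessian is $W + o(1)$ on the segment from $0$ to $z$.
By Taylor's theorem,
$$v + w = -(W + o(1))z, \qquad m(\xi,\eta) = -\tfrac{1}{2}\langle W^{-1}(v+w),v+w \rangle + o(|v+w|^{2}).$$
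We apply the second formula to each of the four pairs in (\ref{minima}), and obtain
$$[\xi,a^{-};\eta,a^{+}] = -\langle W^{-1}v,w \rangle + o(|v|^{2} + |w|^{2}).$$
The first formula, applied to $(\xi,a^{+})$ and $(a^{-},\eta)$, gives $v = -(W + o(1))y$ and $w = -(W + o(1))x$.\\
\rightline{$\Box$}

Define maps $\phi$ and $\psi$ near $0 \in V$ by
$$\phi(x(\eta)) = x(a\eta), \qquad \psi(y(\xi)) = y(a^{-1}\xi).$$
The map $\phi$ is obtained by applying $a$ to $N$ and sliding back to $N$ along the gradient lines of $B_{a^{-}}$.
So it is a smooth local diffeomorphism fixing $0$, and the same is true of $\psi$.
Let $A$ and $A'$ be their derivatives at $0$.

The map $\phi^{-1}$ is the return map of the geodesic flow in the weak unstable manifold of our periodic orbit.
So the eigenvalues of $A$ are the reciprocals of those in Theorem \ref{butler}, and they have modulus less than $1$.
Since $[a^{-1}\xi,a^{-};\eta,a^{+}] = [\xi,a^{-};a\eta,a^{+}]$, Lemma \ref{bilinear} implies
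\begin{equation} \label{adjoint}
\langle WA'y,x \rangle = \langle Wy,Ax \rangle \quad \mbox{ for all } x,y \in V.
\end{equation}
In particular, $A$ and $A'$ have the same eigenvalues.

\subsection{The eigenvalues have equal modulus}

We need the following version of Koenigs' linearization theorem.

\begin{lemma} \label{koenigs}
Suppose that the eigenvalues of $A$ have different moduli.
Let $\lambda \in {\mathbb R}$ be the one of larger modulus, and let $e$ be an eigenvector for it.
Then there is a function $u : \Omega_{a} \rightarrow {\mathbb R}$ such that
$$\lambda^{-n}x(a^{n}\xi) \rightarrow u(\xi)e \quad \mbox{ for every } \xi \in \Omega_{a}.$$
The zero set of $u$ is nonempty, closed and nowhere dense in $\Omega_{a}$.
\end{lemma}

\noindent
{\bf Proof.}
Let $T = A/\lambda$.
Then $T^{n}$ converges to a projection $\Pi$ onto ${\mathbb R}e$, and we can choose a norm on $V$ with $\| T \| = 1$.
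On a small ball about $0$ we have $|\phi^{j}(x)| \leq r^{j}|x|$ for some $r < 1$.
Hence, uniformly on this ball,
$$\lambda^{-1}D\phi(\phi^{j}(x)) = T + O(r^{j}).$$
By the chain rule, the maps $D_{n} = \lambda^{-n}D\phi^{n}$ are uniformly bounded and satisfy $D_{n} = T^{n-m}D_{m} + O(r^{m})$ for $n \geq m$.
It follows that $D_{n}$ converges uniformly, that the limit has image in ${\mathbb R}e$, and that the limit at $0$ is $\Pi$.
Integrating from $0$, we see that $\lambda^{-n}\phi^{n}$ converges to $u_{0}e$, where $u_{0}$ is a $C^{1}$ function with $u_{0}(0) = 0$ and $du_{0}(0) \neq 0$.
After shrinking the ball, the zero set of $u_{0}$ is a one-dimensional $C^{1}$ submanifold containing $0$.

For $\xi \in \Omega_{a}$, the point $x(a^{m}\xi)$ lies in this ball for all large $m$.
So the required limit exists, and $u(\xi) = \lambda^{-m}u_{0}(x(a^{m}\xi))$.
The same $m$ works in a neighborhood of $\xi$, so the zero set of $u$ is closed and nowhere dense.
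It is nonempty because $u_{0}$ has zeros other than $0$.\\
\rightline{$\Box$}

\noindent
{\bf Proof of Proposition \ref{dim3}.}
By Theorem \ref{butler}, it is enough to show that the two eigenvalues of $A$ have the same modulus, for every $a \neq 1$.
Suppose not, and let $\lambda$, $e$ and $u$ be as in Lemma \ref{koenigs}.
The same lemma applied to $a^{-1}$ gives an eigenvector $e'$ of $A'$ for $\lambda$, and a function $s$ on $\Omega_{a}$ with closed nowhere dense zero set, such that
$$\lambda^{-n}y(a^{-n}\xi) \rightarrow s(\xi)e'.$$
By (\ref{adjoint}), the nonzero functional $\langle We',\cdot \rangle$ vanishes on the other eigenvector of $A$.
Hence $\langle We',e \rangle \neq 0$.

Equation (\ref{balanced}) and Lemma \ref{bilinear} now give
$$\lambda^{-2n}\Delta_{a^{2n}}(\xi) \rightarrow -\langle We',e \rangle \, s(\xi)u(\xi).$$
By Proposition \ref{constant}, the product $su$ is constant on $\Omega_{a}$.
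Since $u$ has a zero, this constant is $0$.
So $\Omega_{a}$ is the union of two closed nowhere dense subsets, which is impossible.\\
\rightline{$\Box$}

\section{Flat metrics} \label{flat}

\begin{proposition} \label{flatprop}
Let $g$ be a flat metric on $S$.
Then $\ell_{g}$ satisfies the Horowitz identity if and only if $g$ is branched flat.
\end{proposition}

Let $\widehat{S} \rightarrow S$ be the finite branched cover corresponding to the kernel of the holonomy.
It is a connected translation surface, and its deck group acts on directions as the holonomy group does.
In all but countably many directions, every ray in $\widehat{S}$ that misses the cone points is dense (see \cite{MT}).

By a {\em generic line} we mean a complete geodesic in the universal cover of $S$ that misses the cone points, and whose image in $S$ has all of its lifts to $\widehat{S}$ dense in both time directions.
The set of generic lines is $\Gamma$-invariant and has full Liouville measure.

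\begin{lemma} \label{endpoints}
Distinct generic lines have no common endpoint.
\end{lemma}

\noindent
{\bf Proof.}
The universal cover is CAT(0) and the lines miss the cone points, so they meet at most once.
If they share an endpoint, then they contain disjoint rays that stay a bounded distance apart.

By the Gauss--Bonnet formula, the cone points inside a geodesic quadrilateral have total angle excess at most $2\pi$.
So only finitely many cone points lie between the two rays.
Beyond these points the region between the rays is Euclidean, with straight sides that neither meet nor diverge.
It therefore contains a half-strip of positive width, adjacent to one of the rays, with no cone point in its interior.
But a ray that is dense in $\widehat{S}$ passes arbitrarily close to cone points on each of its sides.\\
\rightline{$\Box$}

\noindent
{\bf Proof of Proposition \ref{flatprop}.}
By Proposition \ref{easy}, the curves $a^{2}bab^{-1}$ and $a^{2}b^{-1}ab$ have the same length in every hyperbolic metric on $S$.
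Leininger's theorem \cite[Theorem 1.4]{L} says that such curves have the same length in every branched flat metric.
(Its proof applies equally to proper powers, since lengths and intersection numbers are homogeneous.)

Conversely, suppose that $\ell_{g}$ satisfies the identity and that the holonomy contains a rotation other than $\pm 1$.
A dense line in $\widehat{S}$ crosses its image under the corresponding deck transformation transversely.
So every generic line $L$ crosses $aL$ for some $a \neq 1$ in $\Gamma$.
Since $\Gamma$ is countable, we can fix $a$ so that this holds for a set of lines of positive measure.

For such a line, Lemma \ref{endpoints} shows that $L$ and $aL$ have four distinct endpoints, and these are linked.
Order each component of $\Omega_{a}$ from $a^{-}$ to $a^{+}$.
Linking means that the endpoints $\xi_{1} < \xi_{2}$ of $L$ lie in the same component and satisfy $\xi_{1} < a^{-1}\xi_{2}$.
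Therefore, for one of the two components $J$, the set
$$E = \{ (\xi_{1},\xi_{2}) \, | \, \xi_{1},\xi_{2} \in J, \ \xi_{1} < a^{-1}\xi_{2} \}$$
has positive $\mu_{g}$-measure.

Let $\nu_{1}$ and $\nu_{2}$ be the images of $\mu_{g}|_{E}$ under the maps $(\xi_{1},\xi_{2}) \mapsto \xi_{1}$ and $(\xi_{1},\xi_{2}) \mapsto a^{-1}\xi_{2}$.
These are nonzero measures on $J$ without atoms.
They are finite on compact sets, because the preimage of a compact set is relatively compact in the space of geodesics.
Formula (\ref{box}) holds for any current without atoms, and it reads
$$-\tfrac{1}{2}\Delta_{a}(\xi) = \mu_{g} \{ (\xi_{1},\xi_{2}) \in E \, | \, \xi_{1} < \xi < a^{-1}\xi_{2} \}.$$
So for $\xi < \xi'$ in $J$,
$$\tfrac{1}{2}\big( \Delta_{a}(\xi) - \Delta_{a}(\xi') \big) = \nu_{1}\big( (\xi,\xi') \big) - \nu_{2}\big( (\xi,\xi') \big).$$
By Proposition \ref{constant}, $\nu_{1} = \nu_{2}$.

Now consider all generic lines with both endpoints in $J$.
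The measure $\nu_{1}$ is concentrated on the set of their smaller endpoints.
Since $a^{-1}\xi_{2}$ is the larger endpoint of $a^{-1}L$, the measure $\nu_{2}$ is concentrated on the set of their larger endpoints.
These two sets are disjoint by Lemma \ref{endpoints}, which is a contradiction.\\
\rightline{$\Box$}

Theorem \ref{main} now follows from Propositions \ref{easy}, \ref{dim2}, \ref{dim3} and \ref{flatprop}.\\

\noindent
{\bf Proof of Corollary \ref{maincor}.}
The hypothesis passes to finite covers, so in proving that the curvature is constant we may assume that $M$ is orientable.
By Proposition \ref{easy}, every pair $(a^{2}bab^{-1},a^{2}b^{-1}ab)$ lies in ${\cal R}(g_{0})$, and hence in ${\cal R}(g)$.
So $g$ has constant curvature by Theorem \ref{main}.
The last statement follows from Mostow rigidity.\\
\rightline{$\Box$}

\section{Consequences and related questions} \label{theend}

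In dimension $2$, the conclusion of Corollary \ref{maincor} cannot be improved in general.
Length functions are analytic on Teichm\"uller space.
So outside a countable union of proper analytic subsets, ${\cal R}(g_{0})$ consists only of the coincidences that hold in every hyperbolic metric.

For special surfaces one can say more.
Suppose that $g_{0}$ is uniformized by a torsion-free normal subgroup of finite index in a cocompact triangle group, and let $G$ be the quotient group.
If ${\cal R}(g_{0}) \subset {\cal R}(g)$, then $g$ is a multiple of a hyperbolic metric whose length function is $G$-invariant.
Since $G$ has only one fixed point in Teichm\"uller space, $g$ is homothetic to $g_{0}$.
Thus the full conclusion of Hao's theorem holds for these surfaces, whether or not they are arithmetic.

The Horowitz identity is linear and is preserved by pointwise limits.
So Proposition \ref{easy} and Theorem \ref{main} also give the following.

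\begin{corollary}
Let $g$ be a negatively curved metric on a closed orientable manifold of dimension $2$ or $3$.
Suppose that $\ell_{g}$ is a pointwise limit of real linear combinations of functions $\ell_{\rho}$, where the $\rho$ are representations into $PSL_{2}({\mathbb C})$.
Then $g$ has constant curvature.
\end{corollary}
\rightline{$\Box$}

The case of a single quasi-Fuchsian representation is a theorem of Fricker and Furman \cite{FF}.

We have not settled Problem \ref{pattern} for non-arithmetic manifolds of dimension at least $4$, where (\ref{trace}) is no longer available.
Proposition \ref{constant} does hold in every dimension.
However, the argument of Section \ref{three} uses that two eigenvalues of different moduli must be real and simple, and this has no analogue for larger unstable spaces.

\begin{question}
Is there a closed negatively curved manifold of dimension at least $4$ whose length function satisfies the Horowitz identity?
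\end{question}

On a surface, the currents that satisfy the identity form a closed convex cone.
It contains Teichm\"uller space, the measured laminations and the branched flat metrics, and Theorem \ref{main} identifies its Riemannian and flat members.

\begin{question}
Does every geodesic current that satisfies the Horowitz identity assign equal intersection numbers to any two curves that have equal length in all hyperbolic metrics?
\end{question}

\end{document}
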